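\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\T}{\mathbb T^3}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\allowdisplaybreaks

\begin{document}

\title[Global regularity for a dense set of large data]{Global smooth solutions to the 3D compressible Navier-Stokes equations with entropy transport for a dense set of large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three dimensional compressible Navier-Stokes equations with constant viscosities and transported entropy, on the torus, for pressure laws of growth $\gamma>9/5$ at infinity. We prove that any smooth initial state without vacuum, of any size, generates a global smooth solution once its density is lowered on a suitable set of arbitrarily small measure. The initial velocity and pressure are not changed, the new density is smooth and positive, and no force is applied. For every fixed initial velocity and pressure, the densities that give a global regular solution form an open and dense set in the $L^1$ topology, among the smooth positive densities below a given bound. The proof combines a regularity criterion along particle paths with a fixed point argument on the initial density.
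\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A viscous gas whose entropy is carried by the flow is described by the system
\begin{align}
&\partial_t\rho+\dv(\rho u)=0,\label{eq1}\\
&\rho(\partial_tu+(u\cdot\nabla)u)-\mu\Delta u-(\mu+\lambda)\nabla\dv u+\nabla P(Z)=0,\label{eq2}\\
&\partial_tZ+\dv(Zu)=0.\label{eq3}
\end{align}
Here $\rho$ is the density, $u$ the velocity and $p=P(Z)$ the pressure. The quotient $\theta=Z/\rho$ is the potential temperature, a function of the entropy, and satisfies $\partial_t\theta+u\cdot\nabla\theta=0$. The viscosities are constants with $\mu>0$ and $\nu:=2\mu+\lambda>0$. For $\theta\equiv1$ one recovers the isentropic Navier-Stokes equations. In the formal low Mach number limit, $Z$ becomes constant and one obtains the nonhomogeneous incompressible Navier-Stokes equations.

Global weak solutions with large data were constructed in the isentropic case by Lions \cite{Lions}, for $P(\rho)=\rho^\gamma$ with $\gamma\geq9/5$, and by Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} for $\gamma>3/2$. This theory was extended to (\ref{eq1})--(\ref{eq3}) by Maltese et al.\ \cite{MMMNPZ}. The uniqueness of such solutions is not known.

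The local theory of smooth solutions goes back to Nash \cite{Nash}; see Luk\'a\v cov\'a-Medvid'ov\'a--Sch\"omer \cite{LS} for local existence and a blow-up criterion for (\ref{eq1})--(\ref{eq3}). For densities that may vanish, strong solutions were first obtained under a compatibility condition on the data, see Cho--Choe--Kim \cite{CCK}. Li \cite{Li} removed this condition for the nonhomogeneous incompressible system by means of time weighted estimates, and obtained an existence time that depends on the density only through its upper bound. See Danchin--Mucha \cite{DM2} for merely bounded densities, and Gong--Li--Liu--Zhang \cite{GLLZ} for the isentropic system.

In three dimensions, with constant viscosities and without symmetry, the global regularity results known to us all contain a small or a large parameter. The data are close to equilibrium in Matsumura--Nishida \cite{MN}, Hoff \cite{Hoff} and Zhai--Li--Zhou \cite{ZLZ}. The energy or a scaling invariant quantity is small in Huang--Li--Xin \cite{HLX} and Xu--Zhong \cite{XZ}. The bulk viscosity is large, with further conditions on the data, in Danchin--Mucha \cite{DM1}. Results for arbitrary data are available in two dimensions when the bulk viscosity grows with the density, see Vaigant--Kazhikhov \cite{VK}; for two dimensional flows with entropy transport, see Fan--Huang \cite{FH}. On the other hand, smooth isentropic flows blow up for certain $\gamma$, as shown by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}, see also \cite{BCG,CGSS}. So one cannot expect global regularity for all data.

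It is then natural to ask whether global regularity holds for a dense set of data. For the incompressible equations, Fursikov \cite{Fur} proved a result of this kind in which the \emph{external force} is perturbed. We show that for (\ref{eq1})--(\ref{eq3}) the answer is affirmative without any force, and that only the initial density has to be perturbed.

We work on $\T=\mathbb R^3/\mathbb Z^3$, with the initial condition
\begin{equation}\label{ic}
(\rho,Z,u)|_{t=0}=(\rho_0,Z_0,u_0).
\end{equation}
The pressure law $P\in C([0,\infty))\cap C^\infty((0,\infty))$ satisfies $P(0)=0$ and
\begin{equation}\label{P}
0<\xi P'(\xi)\leq c_0P(\xi)\quad(\xi>0),\qquad c_0^{-1}\xi^\gamma\leq P(\xi)\leq c_0\xi^\gamma\quad(\xi\geq1),
\end{equation}
for some $c_0\geq1$ and $\gamma>9/5$.

We write $\|f\|_q$ for the norm of $L^q(\T)$, $\bar f=\int f\,dx$ for the mean, $|E|$ for the Lebesgue measure, and $\dot f=\partial_tf+u\cdot\nabla f$. Functions on $\T$ are identified with periodic functions on $\mathbb R^3$. We denote by $\Delta^{-1}f$ the mean zero solution of $\Delta v=f-\bar f$.

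\begin{definition}\label{def}
A solution $(\rho,Z,u)$ to (\ref{eq1})--(\ref{ic}) is called a global regular solution if it belongs to $C^\infty(\T\times[0,\infty))$, the functions $\rho$ and $Z$ are positive, and
$$
\sup_{t\geq0}\big(\|\rho\|_\infty+\|Z\|_\infty+\|\nabla u\|_2^2\big)+\int_0^\infty\|\sqrt\rho\,\dot u\|_2^2\,dt<\infty.
$$
\end{definition}

Our main result is the following.

\begin{theorem}\label{thmmain}
Assume (\ref{P}). Let $u_0,Z_0\in C^\infty(\T)$ with $Z_0>0$, let $\rho_+\in(0,\infty)$, and set
$$
\mathcal D=\{\rho_0\in C^\infty(\T):0<\rho_0\leq\rho_+\}.
$$
Let $\mathcal G$ be the set of $\rho_0\in\mathcal D$ for which (\ref{eq1})--(\ref{ic}) has a global regular solution.

(i) For every $\rho_*\in\mathcal D$ and every $\varepsilon>0$, there is $\rho_0\in\mathcal G$ such that
$$
\rho_0\leq\rho_*\qquad\text{and}\qquad|\{\rho_0\neq\rho_*\}|<\varepsilon.
$$

(ii) The set $\mathcal G$ is open and dense in $\mathcal D$ for the $L^1$ distance.
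\end{theorem}

\begin{remark}\label{remark1}
(i) There is no condition on the size of the data or on the ratio of the viscosities. The solution is unique among smooth solutions. On $\mathcal D$, all the $L^q$ distances with $q<\infty$ define the same topology.

(ii) Apart from a lower bound on the growth at infinity, (\ref{P}) is a mild condition. It holds for $P(\xi)=\xi^\gamma$ with $\gamma>9/5$, and for $P(\xi)=\xi^{7/5}+\delta\xi^2$ with any $\delta>0$. The pure power laws with $\gamma\leq9/5$ are not covered.

(iii) For isentropic data, $\rho_*=Z_0$, the function $Z-\rho$ is a nonnegative solution of the continuity equation. Hence the global solution in Theorem \ref{thmmain}(i) satisfies $\|Z-\rho\|_1\leq\rho_+\varepsilon$ at all times.

(iv) Physically, a small part of the gas is heated at constant pressure. The perturbation is not claimed to be small in $L^\infty$, and it changes the entropy. The theorem therefore does not assert density within the class of isentropic data. Nor does it cover heat conduction, viscous heating or boundaries.
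\end{remark}

The idea of the proof is that a singularity needs inertia, and that the inertia of each particle can be chosen at the initial time. Let $X(t,a)$ be the path of the particle starting at $a$. Suppose that $\int|\nabla u|^2(X(t,a),t)\,dt\leq A$ for every particle that carries mass. Then the supercritical term of the $H^1$ estimate satisfies
$$
\iint\rho|u|^2|\nabla u|^2\,dxdt\leq A\int\rho_0(a)\sup_t|u(X(t,a),t)|^2\,da\leq CA\big(1+\|\sqrt\rho\,\dot u\|_{L^2_{t,x}}\big),
$$
and is absorbed by the dissipation $\|\sqrt\rho\,\dot u\|_{L^2_{t,x}}^2$. By Chebyshev's inequality, few particles violate such a bound, and we make those particles very light. This changes the flow, and with it the set of exceptional particles, so $\rho_0$ is found as a fixed point.

The main difficulty is the pressure, which remains of full strength on the light particles. We show that bounds on three maximal functions along the paths of the \emph{heavy} particles give a bound on the momentum $\rho u$ in $L^\infty(0,T;B^{-3/7}_{\infty,\infty})$ on the \emph{whole} torus. Since $3/7<1/2$, a commutator estimate then makes the pressure terms sublinear as well, see Proposition \ref{prop4.3}.

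\begin{remark}
Several tools are borrowed. The estimates for the effective viscous flux and for $\dot u$ are those of Hoff \cite{Hoff}. We use them with time weights as in \cite{Li}, which is essential because our initial accelerations are not uniformly bounded. The logarithmic estimate of the pressure gradient follows \cite{HLX}. The higher integrability of the pressure, which is the source of the exponent $9/5$, follows Lions \cite{Lions}. The commutator identity (\ref{Pi}) appears in \cite{Lions,Des,VK}. Integrating maximal functions along trajectories is an idea of Crippa--De Lellis \cite{CDL}; see also Vasseur \cite{Vas} and Yang \cite{Yang} for the incompressible equations.
\end{remark}

Section \ref{sec2} contains some auxiliary lemmas. In Section \ref{sec3} we prove estimates that do not depend on the lower bound or the smoothness of the initial density. Section \ref{sec4} contains the estimates along particle paths, and Theorem \ref{thmmain} is proved in Section \ref{sec5}.

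\section{Preliminaries}\label{sec2}

In the unknowns $(p,\theta,u)$, system (\ref{eq1})--(\ref{eq3}) is of symmetric hyperbolic-parabolic type, and the classical local theory gives the following.

\begin{lemma}[cf.\ \cite{VH,Kaw}]\label{lemloc}
For smooth data with $\rho_0,Z_0>0$, problem (\ref{eq1})--(\ref{ic}) has a unique smooth solution, with $\rho,Z>0$, on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|(\rho,Z,u)\|_{H^3}+\|1/\rho\|_\infty+\|1/Z\|_\infty$ is unbounded on $[0,T^*)$. If $T<T^*$ and a sequence of data converges in $C^\infty$ to the given data, then the corresponding solutions eventually exist on $[0,T]$, and converge in $C^\infty(\T\times[0,T])$.
\end{lemma}

We denote by $\langle f\rangle_{x,r}$ the average of $f$ over the ball $B_r(x)\subset\mathbb R^3$, and set $\cM f(x)=\sup_{0<r\leq2}\langle|f|\rangle_{x,r}$. The operator $\cM$ is bounded on $L^q(\T)$ for $q>1$.

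\begin{lemma}\label{lemmax}
For $v\in C^1(\T)$, $x\in\T$ and $0<r\leq2$,
$$
\langle|v-v(x)|^2\rangle_{x,r}^{1/2}\leq Cr\big(\cM(|\nabla v|^{3/2})(x)\big)^{2/3}.
$$
\end{lemma}

\begin{proof}
With $\langle v\rangle_{x,r}$ in place of $v(x)$, this is the Sobolev--Poincar\'e inequality. Applying it on the balls $B_{2^{-j}r}(x)$, $j\geq0$, and summing, we obtain the same bound for $|\langle v\rangle_{x,r}-v(x)|$.
\end{proof}

Let $\cR_{ij}=\partial_i\partial_j\Delta^{-1}$. We recall the logarithmic inequality
\begin{equation}\label{log}
\|\cR_{ij}f\|_\infty\leq C+C\|f\|_\infty\log(e+\|\nabla f\|_4).
\end{equation}
It follows by bounding the $k$-th Littlewood--Paley block of $\cR_{ij}f$ by $C\min\{\|f\|_\infty,2^{-k/4}\|\nabla f\|_4\}$. We also use the negative H\"older norm
$$
\|m\|_*=\sup\;r^{3/7}\left|r^{-3}\int_{\mathbb R^3}\varphi\Big(\frac{x-x_0}r\Big)m(x)\,dx\right|,
$$
where the supremum is over $x_0\in\mathbb R^3$, $0<r\leq1$ and $\varphi\in C_c^1(B_1(0))$ with $\|\varphi\|_{C^1}\leq1$.

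\begin{lemma}\label{lemcom}
For smooth $m$ and $v$ on $\T$, we have $\|\nabla\Delta^{-1}m\|_\infty\leq C\|m\|_*$, and the commutator $[v,\cR_{ij}]m=v\cR_{ij}m-\cR_{ij}(vm)$ satisfies
$$
\|[v,\cR_{ij}]m\|_{16/5}\leq C\|m\|_*\|v\|_{H^1},\qquad\|[v,\cR_{ij}]m\|_\infty\leq C\|m\|_*\|v\|_{W^{1,6}}.
$$
\end{lemma}

\begin{proof}
Let $\Delta_k$, $k\geq-1$, be the Littlewood--Paley blocks, and $S_k=\sum_{l<k}\Delta_l$, as in \cite{BCD}. By a partition of unity, a Schwartz function is a sum of functions supported in unit balls, with summable $C^1$ norms. Hence $\|\Delta_km\|_\infty\leq C2^{3k/7}\|m\|_*$, and the first assertion follows by summation. Next, write $\cR=\cR_{ij}$ and
$$
[v,\cR]m=\sum_k[S_{k-1}v,\cR]\Delta_km+\sum_k[\Delta_kv,\cR]S_{k+2}m.
$$
In the $k$-th term of the first sum, $\cR$ acts on frequencies of size $2^k$, where it is the convolution with $2^{3k}\phi(2^k\cdot)$ for a Schwartz function $\phi$. The $L^q$ norm of this term is thus at most $C2^{-k}\|\nabla S_{k-1}v\|_q\|\Delta_km\|_\infty$. On frequencies bounded by $C2^k$, the operator $\cR$ has norm at most $C(k+2)$ in every $L^q$, $1\leq q\leq\infty$. The $k$-th term of the second sum is thus at most $C(k+2)\|\Delta_kv\|_q\|S_{k+2}m\|_\infty$. By Bernstein's inequality, for $r\leq q$ both terms are bounded by
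$$
C(k+2)\,2^{-k(\frac47-\frac3r+\frac3q)}\|m\|_*\|v\|_{W^{1,r}}.
$$
The number $\frac47-\frac3r+\frac3q$ equals $\frac1{112}$ for $(r,q)=(2,\frac{16}5)$, and $\frac1{14}$ for $(r,q)=(6,\infty)$. In both cases the series converges.
\end{proof}

The last lemma is a form of Zlotnik's inequality \cite{Zlo}.

\begin{lemma}\label{lemzlo}
Let $\xi>0$ and $\pi$ be $C^1$ functions on $[s,s']$, with $\xi(s)\leq R$, $|\pi|\leq L$ and
$$
(\nu\log\xi+\pi)'\leq-P(\xi)+f.
$$
Suppose that $\int_{t_1}^{t_2}f\,dt\leq L+P(R)(t_2-t_1)$ whenever $s\leq t_1\leq t_2\leq s'$. Then $\xi\leq Re^{3L/\nu}$.
\end{lemma}

\begin{proof}
If $\xi(t_2)>R$, let $t_1$ be the last time before $t_2$ with $\xi(t_1)=R$. Since $P(\xi)\geq P(R)$ on $[t_1,t_2]$, integration gives $\nu\log(\xi(t_2)/R)\leq3L$.
\end{proof}

\section{Estimates uniform in the initial density}\label{sec3}

Fix $m_0>0$, and call $\rho_0\in\mathcal D$ \emph{admissible} if $\int\rho_0\,dx\geq m_0$. In this section and the next, $(\rho,Z,u)$ is the smooth solution given by Lemma \ref{lemloc} for an admissible density. Unless further dependence is indicated, constants depend only on $\mu,\lambda,P,Z_0,u_0,\rho_+$ and $m_0$.

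Let $U=\int\rho_0u_0\,dx/\int\rho_0\,dx$, so that $|U|\leq\|u_0\|_\infty$. We always replace the solution by its Galilean transform $(\rho,Z,u-U)(x+Ut,t)$, which does not affect Definition \ref{def}. Then $\int\rho u\,dx=\int\rho\dot u\,dx=0$ at all times. We use the notation
$$
y=\|\nabla u\|_2^2,\qquad z=\|\sqrt\rho\,\dot u\|_2^2,\qquad\cY(t)=\sup_{[0,t]}\|Z\|_\infty+\sup_{[0,t]}y+\int_0^tz\,ds.
$$

\subsection{Basic estimates}
Let $\omega=\curl u$ and $H(\xi)=\xi\int_1^\xi P(\sigma)\sigma^{-2}d\sigma$. The function $H$ is continuous and strictly convex on $[0,\infty)$, and is comparable to $\xi^\gamma$ for large $\xi$. The energy identity reads
\begin{equation}\label{enid}
\frac d{dt}\int\Big(\frac12\rho|u|^2+H(Z)\Big)dx+\mu\|\omega\|_2^2+\nu\|\dv u\|_2^2=0.
\end{equation}
Moreover, $\rho/Z$ is constant along particle paths. Therefore
\begin{equation}\label{en}
\sup_t\int(\rho|u|^2+p+Z^\gamma)\,dx+\int_0^{T^*}y\,dt\leq C,\qquad\rho\leq\kappa Z,
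\end{equation}
where $\kappa=\rho_+/\min Z_0$. We fix constants $p^*$ and $K$ such that
$$
\bar p(t)\leq p^*\ \text{ for all }t,\qquad K\geq\max\{1,\|Z_0\|_\infty\},\qquad P(K)\geq2p^*.
$$
Since $m_0|\bar f|\leq|\int\rho f\,dx|+\|\rho\|_{6/5}\|f-\bar f\|_6$, we have
\begin{equation}\label{poin}
\|f\|_6\leq C\|\nabla f\|_2+C\Big|\int\rho f\,dx\Big|.
\end{equation}
In particular, $\|u\|_6\leq C\|\nabla u\|_2$ and $\|\dot u\|_6\leq C\|\nabla\dot u\|_2$.

In terms of the effective viscous flux $G=\nu\dv u-p+\bar p$, which has mean zero, (\ref{eq2}) becomes $\rho\dot u=\nabla G-\mu\curl\omega$. Thus, for $1<q<\infty$,
\begin{equation}\label{ell}
\begin{gathered}
\|\nabla G\|_q+\|\nabla\omega\|_q\leq C_q\|\rho\dot u\|_q,\qquad\|\nabla^2u\|_q\leq C_q(\|\rho\dot u\|_q+\|\nabla p\|_q),\\
\|\nabla u\|_6\leq C(\|\rho\dot u\|_2+\|p\|_6).
\end{gathered}
\end{equation}
The functional $\cE=\mu\|\omega\|_2^2+\nu^{-1}\|G\|_2^2$ satisfies
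\begin{equation}\label{equiv}
y\leq C(\cE+\|p-\bar p\|_2^2),\qquad\cE\leq C(y+\|p-\bar p\|_2^2).
\end{equation}
Testing the momentum equation with $\partial_tu$ gives
$$
\cE'+2z=2\int\rho\dot u\cdot(u\cdot\nabla)u\,dx-\frac2\nu\int G\,\partial_tp\,dx.
$$
Here $\partial_tp=-\dv(pu)+(p-ZP'(Z))\dv u$. By (\ref{P}), the last integral is at most $C\|p\|_3\,y^{1/2}\|\nabla G\|_2$ in absolute value. Hence
\begin{equation}\label{H1}
\cE'+z\leq C\int\rho|u|^2|\nabla u|^2\,dx+C\|\rho\|_\infty\|p\|_3^2\,y.
\end{equation}
If $Z\leq R$, the first integral is at most $C(R)\|u\|_6^2\|\nabla u\|_2\|\nabla u\|_6\leq C(R)y^{3/2}(z^{1/2}+1)$, so that
\begin{equation}\label{H1R}
\cE'+\tfrac12z\leq C(R)(y+y^3).
\end{equation}

Finally, $\nu(\partial_t+u\cdot\nabla)\log Z=-p+\bar p-G$. Lemma \ref{lemzlo}, with $\pi=0$, gives the following fact. Suppose that $\|Z(s)\|_\infty\leq R$, that $P(R)\geq p^*+L$, and that $\int_I\|G\|_\infty dt\leq L$ for all intervals $I\subset[s,s']$ of length at most one. Then
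\begin{equation}\label{ZG}
Z\leq Re^{3L/\nu}\quad\text{on }\T\times[s,s'].
\end{equation}

\subsection{Time weighted estimates}

\begin{proposition}\label{prop3.1}
Suppose that $Z\leq R$ and $y\leq Y$ on $I=[s,s+\ell]\subset[0,T^*)$, where $\ell\leq T$. Then, with $C=C(R,Y,T)$,
$$
\sup_I(t-s)z+\int_I\big(z+(t-s)\|\nabla\dot u\|_2^2\big)dt\leq C,\qquad\int_I\|G\|_\infty\,dt\leq C\Big(\ell\int_Iz\,dt\Big)^{1/4}.
$$
\end{proposition}

\begin{proof}
The bound on $\int_Iz\,dt$ follows from (\ref{equiv}) and (\ref{H1R}). Write (\ref{eq2}) as $\rho\dot u_i=\partial_j\Sigma_{ij}$, where
$$
\Sigma_{ij}=S_{ij}(u)-p\delta_{ij},\qquad S_{ij}(u)=\mu\partial_ju_i+(\mu+\lambda)\delta_{ij}\dv u.
$$
Applying $\partial_t+\dv(u\,\cdot)$, we get
$$
\rho(\partial_t+u\cdot\nabla)\dot u_i=\partial_j\big(\dot\Sigma_{ij}+\Sigma_{ij}\dv u-\Sigma_{ik}\partial_ku_j\big).
$$
The expression in brackets equals $S_{ij}(\dot u)+O(|\nabla u|^2+p|\nabla u|)$. We test with $\dot u$, and use $\|\nabla u\|_4^4\leq\|\nabla u\|_2\|\nabla u\|_6^3$ together with (\ref{ell}), to obtain
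$$
z'+c\|\nabla\dot u\|_2^2\leq C(\|\nabla u\|_4^4+y)\leq C(1+z^2).
$$
Multiplying by $t-s$ and applying Gronwall's inequality gives the first assertion. Next,
$$
\|G\|_\infty\leq C\|\nabla G\|_2^{1/2}\|\nabla G\|_6^{1/2}\leq Cz^{1/4}\big((t-s)\|\nabla\dot u\|_2^2\big)^{1/4}(t-s)^{-1/4},
$$
and H\"older's inequality gives the second.
\end{proof}

\begin{proposition}\label{prop3.2}
Suppose that $Z\leq R$ and $y\leq Y$ on $[0,\tau)$, where $\tau\leq\min\{T,T^*\}$ and $T<\infty$. Then $\tau<T^*$, and
\begin{multline*}
\sup_{[0,\tau]}\big(\|\nabla Z\|_4+\|\nabla p\|_4+t\|u\|_{H^2}^2\big)\\
+\int_0^\tau\big(\|\nabla u\|_\infty+t\|\nabla^2u\|_4^2\big)dt\leq C(R,Y,T).
\end{multline*}
\end{proposition}

\begin{proof}
Since $\|\rho\dot u\|_4\leq Cz^{1/8}(t\|\nabla\dot u\|_2^2)^{3/8}t^{-3/8}$, Proposition \ref{prop3.1} gives
$$
\int_0^\tau\big(\|\rho\dot u\|_4+t\|\rho\dot u\|_4^2\big)dt\leq C.
$$
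Let $f=e+\|\nabla\log Z\|_4$. By (\ref{P}), $\|\nabla Z\|_4+\|\nabla p\|_4\leq Cf$. Differentiating $(\partial_t+u\cdot\nabla)\log Z=-\dv u$, we find
$$
f'\leq C\|\nabla u\|_\infty f+C\|\nabla^2u\|_4.
$$
Let $\cL=\mu\Delta+(\mu+\lambda)\nabla\dv$. Then $\cL(u-\nu^{-1}\nabla\Delta^{-1}p)=\rho\dot u$, so (\ref{log}) yields $\|\nabla u\|_\infty\leq C(\|\rho\dot u\|_4+\log f)$. With (\ref{ell}), it follows that
$$
(\log f)'\leq C(1+\|\rho\dot u\|_4)\log f.
$$
Thus $f\leq C$, and the stated bounds follow from (\ref{ell}) and Proposition \ref{prop3.1}.

It remains to show that $\tau<T^*$, and here the constants may depend on the solution. As $\log\rho$ solves the same equation as $\log Z$, both are bounded in $W^{1,4}\subset L^\infty$ on $[0,\tau)$. On $[\tau/2,\tau)$, $u$ is bounded in $H^2$. Let $E_3=1+\|(\rho,Z,u)\|_{H^3}^2$. The Leibniz rule and the embedding $H^1\subset L^4$ give
$$
\frac d{dt}\|(\rho,Z)\|_{H^3}^2\leq C\|\nabla^2u\|_4E_3+C\|u\|_{H^4}E_3^{1/2},
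$$
and, for $|\alpha|\leq2$,
$$
\|[\partial^\alpha,\rho^{-1}]\cL u\|_2+\|(u\cdot\nabla)u+\rho^{-1}\nabla p\|_{H^2}\leq C\|\nabla^3u\|_4+C(1+\|\nabla^2u\|_4)E_3^{1/2}.
$$
Divide (\ref{eq2}) by $\rho$, apply $\partial^\alpha$, and test with $-\cL\partial^\alpha u$. The resulting dissipation controls $\|\nabla^2u\|_{H^2}^2$, and $\|\nabla^3u\|_4\leq C\|u\|_{H^3}^{1/4}\|u\|_{H^4}^{3/4}$. We obtain
$$
E_3(t)\leq C+C\int_{\tau/2}^t(1+\|\nabla^2u\|_4^2)E_3\,ds.
$$
Hence $E_3$ is bounded, and Lemma \ref{lemloc} applies.
\end{proof}

\subsection{Short times and large times}

\begin{proposition}\label{prop3.3}
(i) There are constants $t_0\in(0,\frac12]$ and $C_0\geq1$ such that $T^*>2t_0$ and $\cY(2t_0)\leq C_0$.

(ii) For every $R>0$ there is $\delta(R)>0$ with the following property. If, at some time $s<T^*$,
$$
\|Z\|_\infty\leq R\qquad\text{and}\qquad y+\|p-\bar p\|_2^2\leq\delta(R),
$$
then the solution is a global regular solution.
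\end{proposition}

\begin{proof}
In both parts we may take $R\geq K$ with $P(R)\geq p^*+1$. Set $R_1=2Re^{3/\nu}$.

(i) As long as $Z\leq R_1$, (\ref{equiv}) and (\ref{H1R}) give $\cE'\leq C(1+\cE)^3$, so $y\leq C$ up to a fixed positive time. Proposition \ref{prop3.1} then gives $\int_0^t\|G\|_\infty ds\leq Ct^{1/4}\leq1$ for $t\leq2t_0$, if $t_0$ is small. By (\ref{ZG}), $Z\leq R_1/2$. A continuity argument and Proposition \ref{prop3.2} prove (i).

(ii) The mean $\bar Z$ is a fixed positive constant. For $\xi\in[0,R_1]$, the quantities
$$
H(\xi)-H(\bar Z)-H'(\bar Z)(\xi-\bar Z),\qquad|P(\xi)-P(\bar Z)|^2,\qquad|\xi-\bar Z|^2
$$
are comparable. So, if $Z\leq R_1$, then $\|p-\bar p\|_2\leq\|p-P(\bar Z)\|_2\leq C\|Z-\bar Z\|_2$ and
$$
\|Z-\bar Z\|_2^2\leq C\int(p-P(\bar Z))(Z-\bar Z)\,dx=C\int(p-\bar p)(Z-\bar Z)\,dx,
$$
with $C=C(R)$. Thus $\int(H(Z)-H(\bar Z))\,dx$ is comparable to $\|p-\bar p\|_2^2$.

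Consider $t\geq s$ such that $Z\leq R_1$ and $y\leq1$ on $[s,t]$. By (\ref{enid}) and (\ref{poin}), $\|p-\bar p\|_2^2+\int_s^ty\,dt'\leq C\delta$. By (\ref{equiv}) and (\ref{H1R}), $y+\int_s^tz\,dt'\leq C\delta$. By Proposition \ref{prop3.1}, $\int_I\|G\|_\infty dt'\leq C\delta^{1/4}$ on subintervals of length at most one. For small $\delta$ we conclude that $y\leq1/2$ and, by (\ref{ZG}), $Z\leq R_1/2$. By continuity and Proposition \ref{prop3.2}, $T^*=\infty$ and these bounds hold for all $t\geq s$.
\end{proof}

\section{Estimates along particle paths}\label{sec4}

In this section we attach to each particle a number $\beta$ which measures how rough the flow is along its path. We show that $\beta$ is small for most particles. We then show that the solution obeys uniform bounds if the particles with large $\beta$ are light.

\subsection{The scheme}
We take four parameters
$$
M\geq\max\{16K,C_0\},\qquad A\geq1,\qquad\Lambda\geq C_0,\qquad T\geq1,
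$$
which will be chosen in this order. The function
\begin{equation}\label{N}
N(t)=\frac1{3\kappa M}\sup_{[0,t]}\|\rho\|_\infty+\frac{\cY(t)}\Lambda+\frac tT
\end{equation}
is continuous and strictly increasing on $[0,T^*)$. By Proposition \ref{prop3.3}, $N(2t_0)\leq3$, and by Proposition \ref{prop3.2}, $N$ exceeds $3$ before $T^*$. So there is a unique $\tau\in[2t_0,T^*)$ with $N(\tau)=3$, and
\begin{equation}\label{stop}
\rho\leq9\kappa M\ \text{ on }[0,\tau],\qquad\cY(\tau)\leq3\Lambda,\qquad\tau\leq3T.
\end{equation}
By Proposition \ref{prop3.2}, $\|u\|_\infty\leq C(\Lambda,T)$ on $[t_0,\tau]$. Since $\rho\leq3\kappa\Lambda$, we can fix $r_0=r_0(\Lambda,T)\in(0,1]$ such that
\begin{equation}\label{r0}
\|\rho u\|_\infty\leq r_0^{-3/7}\quad\text{on }[t_0,\tau].
\end{equation}
Define
\begin{gather*}
g_1=\big(\cM(|\nabla u|^{3/2})\big)^{2/3},\qquad g_2=\cM\big((p-P(2K))_+\big),\\
g_3(x,t)=\sup_{r_0\leq r\leq2}\langle\rho|u|\rangle_{x,r},\qquad g=g_1^2+g_2^{5/3}+g_3^{10/3}.
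\end{gather*}
Let $X(t,a)$ be the flow of $u$, with $X(0,a)=a$, and set
\begin{equation}\label{beta}
\beta(a)=\frac1M\sup_{0\leq t\leq\tau}Z(X(t,a),t)+\frac1A\int_{t_0}^\tau g(X(t,a),t)\,dt.
\end{equation}
Note that $X(t,\cdot)$ maps the measures $\rho_0\,da$ and $Z_0\,da$ to $\rho\,dx$ and $Z\,dx$, respectively.

\begin{proposition}\label{prop4.1}
There is $C_*=C_*(\Lambda,T)$ such that $|\beta(a)-\beta(a')|\leq C_*|a-a'|^{1/4}$ for every admissible $\rho_0$. The map $\rho_0\mapsto\beta$ is continuous from the admissible densities, with the $C^\infty$ topology, to $C(\T)$.
\end{proposition}

\begin{proof}
We use Proposition \ref{prop3.2} and the embedding $W^{1,4}\subset C^{1/4}$, with constants depending on $\Lambda$ and $T$. The maps $X(t,\cdot)$ are uniformly Lipschitz. The functions $Z$, $p$, and hence $g_2$, are uniformly bounded in $C^{1/4}$. By (\ref{r0}) and the restriction $r\geq r_0$, $g_3$ is uniformly bounded and Lipschitz. By Minkowski's inequality, $\|g_1\|_{C^{1/4}}\leq C\|\nabla^2u\|_4$, so $\int_{t_0}^\tau\|g_1^2\|_{C^{1/4}}dt\leq C$. This proves the first assertion.

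If $\rho_0^n\to\rho_0$ in $C^\infty$, then by Lemma \ref{lemloc} the solutions converge smoothly on an interval $[0,\tau']$ with $\tau'>\tau$. So the functions $N^n$ converge uniformly to $N$. As $N$ is strictly increasing, $\tau^n\to\tau$. The flows and the functions $g_i$ also converge uniformly, and hence so does $\beta$.
\end{proof}

\subsection{The exceptional particles}
Let
$$
\Pi=\Delta^{-1}\dv(\rho u),\qquad\cC=\sum_{i,j}[u_j,\cR_{ij}](\rho u_i).
$$
Applying $\Delta^{-1}\dv$ to (\ref{eq2}) gives $G=\partial_t\Pi+\sum_{i,j}\cR_{ij}(\rho u_iu_j)$, that is,
\begin{equation}\label{Pi}
\dot\Pi-\nu\dv u=\bar p-p+\cC.
\end{equation}

\begin{proposition}\label{prop4.2}
For every admissible $\rho_0$,
$$
|\{\beta>1/2\}|\leq CM^{-(5\gamma-9)/6}+\frac{C(M)}A,
$$
with constants independent of $A$, $\Lambda$ and $T$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{53}
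\int_0^\tau\int_{\{Z\geq2K\}}Z^{5\gamma/3}\,dxdt\leq CM.
\end{equation}
Let $b=b(Z)=(Z^{2\gamma/3}-K^{2\gamma/3})_+$. Then $\partial_tb+\dv(bu)=(b-Zb')\dv u$ almost everywhere, with $|b-Zb'|\leq C(b+1)$. Multiplying (\ref{Pi}) by $b$, we get
$$
\int b(p-\bar p)\,dx+\frac d{dt}\int b\Pi\,dx=\int\big(\nu b\dv u+b\,\cC+(b-Zb')\Pi\dv u\big)dx.
$$
Where $b>0$ we have $p-\bar p\geq p/2\geq c(b^{3/2}+b)$. So Young's inequality gives
$$
c\int b^{5/2}dx+\frac d{dt}\int b\Pi\,dx\leq C\big(y+\|\Pi\|_2^2+\|\cC\|_{5/3}^{5/3}+\|\Pi\dv u\|_{5/3}^{5/3}\big).
$$
By (\ref{en}), (\ref{poin}) and (\ref{stop}),
\begin{gather*}
\|\Pi\|_2\leq C\|\rho u\|_{6/5}\leq C\|\rho\|_{3/2}\|u\|_6\leq Cy^{1/2},\\
\|\Pi\|_{10}\leq C\|\rho u\|_{30/13}\leq C\|\rho u\|_2^{4/5}\|\rho u\|_6^{1/5}\leq CM^{3/5}y^{1/10},\\
\|\cC\|_{5/3}+\|\Pi\dv u\|_{5/3}\leq Cy^{1/2}\|\rho u\|_{30/13}\leq C(My)^{3/5}.
\end{gather*}
Also $|\int b\Pi\,dx|\leq\|b\|_{3/2}\|\Pi\|_3\leq CM^{1/2}$. Integration in time proves (\ref{53}).

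Let $E_1$ be the set of $a$ with $\sup_{t\leq\tau}Z(X(t,a),t)>M/4$. Along such a path, $\log Z$ increases from $\log(M/8)$ to $\log(M/4)$, and therefore
$$
\log2\leq\int_0^\tau\big(|\dv u|\,1_{\{Z\geq M/8\}}\big)(X(t,a),t)\,dt.
$$
We integrate over $E_1$ against $Z_0\,da$. By (\ref{en}) and (\ref{53}),
$$
|E_1|\leq C\int_0^\tau\int_{\{Z\geq M/8\}}Z|\dv u|\,dxdt\leq C\big(M^{2-5\gamma/3}M\big)^{1/2}=CM^{-(5\gamma-9)/6}.
$$

On $E_2=\{\beta>1/2\}\setminus E_1$, the time integral in (\ref{beta}) exceeds $A/4$, and $Z\leq M/4$ along the path. Integrating against $Z_0\,da$ again, we find $A|E_2|\leq CM\int_{t_0}^\tau\int g\,dxdt$. By the maximal inequality,
$$
\int g\,dx\leq Cy+C\int_{\{Z\geq2K\}}p^{5/3}dx+C\|\rho u\|_2^{4/3}\|\rho u\|_6^2.
$$
The time integral of the right-hand side is at most $C(M)$, which completes the proof.
\end{proof}

\subsection{Estimates uniform in $\Lambda$ and $T$}
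The next proposition is the regularity criterion on which the paper rests.

\begin{proposition}\label{prop4.3}
There are constants $\Lambda_0=\Lambda_0(M,A)$, independent of $\Lambda$ and $T$, and $h_0=h_0(\Lambda,T)>0$, with the following property. If $\rho_0$ is admissible and
\begin{equation}\label{light}
\rho_0(a)\leq h_0\rho_+\quad\text{whenever }\beta(a)\geq3,
\end{equation}
then $\rho\leq3\kappa M$ on $[0,\tau]$ and $\cY(\tau)\leq\Lambda_0$.
\end{proposition}

\begin{proof}
Call the particle $a$ \emph{light} if $\beta(a)\geq3$, and \emph{heavy} otherwise. Along a light path, $\rho\leq h_0\kappa Z\leq3h_0\kappa\Lambda$. Since $\|u\|_\infty\leq C(\Lambda,T)$ on $[t_0,\tau]$, we can choose $h_0$ so that
\begin{equation}\label{light2}
\rho\leq\kappa\ \text{ on }[0,\tau],\qquad\rho|u|+\rho|u|^2\leq1\ \text{ on }[t_0,\tau],
\end{equation}
along light paths. Along heavy paths, $\rho\leq\kappa Z\leq3\kappa M$ and
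\begin{equation}\label{heavy}
\int_{t_0}^\tau\big(g_1^2+g_2^{5/3}+g_3^{10/3}\big)(X(t,a),t)\,dt\leq3A.
\end{equation}
This proves the bound on $\rho$. As $\cY(t_0)\leq C_0$, it remains to work on $[t_0,\tau]$. In the rest of the proof, constants may depend on $M$ and $A$, but not on $\Lambda$, $T$ or $r_0$. Set
$$
Y=1+\sup_{[t_0,\tau]}y+\int_{t_0}^\tau z\,dt.
$$

\textbf{Claim 1:} $\|\rho u\|_*\leq C$ on $[t_0,\tau]$.

Fix $t\in[t_0,\tau]$ and a ball $B_r(x_0)$ with $r\leq1$. If $r<r_0$, the required bound follows from (\ref{r0}). If the ball contains only light particles at time $t$, it follows from (\ref{light2}). In the remaining case the ball contains the position of a heavy particle, whose path we denote by $X(\cdot)$. After translating the test function, it suffices to prove $|F(t)|\leq Cr^{-3/7}$ for
$$
F(s)=r^{-3}\int_{\mathbb R^3}\varphi\Big(\frac{x-X(s)}r\Big)(\rho u)(x,s)\,dx,
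$$
where $r_0\leq r\leq1$, $\varphi\in C_c^1(B_2(0))$ and $\|\varphi\|_{C^1}\leq1$.

Below, the functions $g_i$ are evaluated at $(X(s),s)$. Clearly $|F|\leq Cg_3$. By the momentum equation in conservative form,
$$
|F'|\leq\frac Cr\big\langle\rho|u|\,|u-u(X)|+p+|\nabla u|\big\rangle_{X,2r}.
$$
Lemma \ref{lemmax} gives $\langle|u-u(X)|^2\rangle_{X,2r}^{1/2}\leq Crg_1$. On the ball of radius $2$, together with (\ref{poin}), it also gives $|u(X)|\leq C(g_1+y^{1/2})$. Therefore
$$
|F'|\leq C(g_1^2+y)+\frac Cr(1+g_1+g_2).
$$
Since $\tau\geq2t_0$, there is an interval $J\subset[t_0,\tau]$ of length $\ell=t_0r^{10/7}$ that contains $t$. By (\ref{heavy}), (\ref{en}) and H\"older's inequality,
$$
|F(t)|\leq\frac1\ell\int_J|F|\,ds+\int_J|F'|\,ds\leq C\big(\ell^{-3/10}+1+r^{-1}\ell^{2/5}\big)\leq Cr^{-3/7}.
$$
This proves Claim 1. By Lemma \ref{lemcom} and (\ref{poin}), it implies that on $[t_0,\tau]$
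\begin{equation}\label{com}
\|\Pi\|_\infty\leq C,\qquad\|\cC\|_{16/5}\leq Cy^{1/2},\qquad\|\cC\|_\infty\leq C\|\nabla u\|_6.
\end{equation}

\textbf{Claim 2:} $\displaystyle\sup_{[t_0,\tau]}\|p\|_2^2\leq CY^{3/5}$ and $\displaystyle\int_{t_0}^\tau\|p\|_3^2\,y\,dt\leq CY^{32/33}$.

Let $W=Ze^{\Pi/\nu}$. By (\ref{com}), $W$ is comparable to $Z$, and by (\ref{Pi}),
\begin{equation}\label{W}
\nu(\partial_t+u\cdot\nabla)\log W=\bar p-p+\cC.
\end{equation}
Choose a constant $W_0$ such that $W(\cdot,t_0)\leq W_0$, and such that $W\geq W_0$ implies $Z\geq K$. With $k=\frac{11}5\gamma-1>0$, put
$$
\Phi(w)=\int_0^w(\sigma-W_0)_+^k\,\frac{d\sigma}\sigma,\qquad V=Z(W-W_0)_+^k.
$$
Where $V>0$, we have $\bar p\leq p/2$ and $V\leq Cp^{11/5}$. Distinguishing the cases $|\cC|\leq p/4$ and $|\cC|>p/4$, we see that $V|\cC|\leq\frac14Vp+C|\cC|^{16/5}$. Hence (\ref{eq3}), (\ref{W}) and (\ref{com}) give
$$
\nu\frac d{dt}\int Z\Phi(W)\,dx=\int V(\bar p-p+\cC)\,dx\leq-\frac14\int Vp\,dx+Cy^{8/5}.
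$$
On $\{W\geq2W_0\}$, both $Z\Phi(W)$ and $V$ are at least $cp^{11/5}$. Let $p_1=p\,1_{\{W\geq2W_0\}}$, so that $p\leq p_1+C$. Since $\int y\,dt\leq C$, integration in time yields
$$
\sup_{[t_0,\tau]}\int p_1^{11/5}dx+\int_{t_0}^\tau\|p_1\|_{16/5}^{16/5}\,dt\leq CY^{3/5}.
$$
The first assertion follows. For the second, we use $\|p_1\|_3\leq\|p\|_1^{1/33}\|p_1\|_{16/5}^{32/33}$ and H\"older's inequality:
\begin{align*}
\int_{t_0}^\tau\|p\|_3^2\,y\,dt&\leq C+C\Big(\int_{t_0}^\tau\|p_1\|_{16/5}^{16/5}dt\Big)^{\frac{20}{33}}\Big(\int_{t_0}^\tau y^{\frac{33}{13}}dt\Big)^{\frac{13}{33}}\\
&\leq C+CY^{\frac{12}{33}}\,Y^{\frac{20}{33}}.
\end{align*}

\textbf{Claim 3:} $Y\leq C$.

By (\ref{light2}), the light particles contribute at most $\int y\,dt\leq C$ to $\int_{t_0}^\tau\int\rho|u|^2|\nabla u|^2dxdt$. By (\ref{heavy}) and $|\nabla u|\leq g_1$, the heavy particles contribute at most
\begin{align*}
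3A\int\rho_0(a)\sup_{[t_0,\tau]}|u(X(t,a),t)|^2da&\leq3A\Big(\|\sqrt\rho\,u\|_2^2(t_0)+2\int_{t_0}^\tau\|\sqrt\rho\,u\|_2\,z^{1/2}dt\Big)\\
&\leq CY^{1/2},
\end{align*}
where we used $\|\sqrt\rho\,u\|_2^2\leq Cy$. We now integrate (\ref{H1}) from $t_0$, and use (\ref{equiv}) and Claim 2, to get
$$
Y\leq C\big(Y^{1/2}+Y^{3/5}+Y^{32/33}\big).
$$
As $Y$ is finite, Claim 3 follows.

\textbf{Claim 4:} $Z\leq C$ on $[t_0,\tau]$.

Let $Q=\sup_{[t_0,\tau]}\|p\|_\infty$, so that $\|p\|_6\leq CQ^{5/6}$. By (\ref{com}) and (\ref{ell}), the function $f=p^*+\|\cC\|_\infty$ satisfies $f\leq C(1+z+Q^{5/6})$. By Claim 3,
$$
\int_{t_1}^{t_2}f\,dt\leq C+C(1+Q^{5/6})(t_2-t_1).
$$
We apply Lemma \ref{lemzlo} to (\ref{W}) along each particle path, with $\xi=Z$, $\pi=\Pi$, $L=C$, and $R^\gamma$ a sufficiently large constant multiple of $1+Q^{5/6}$. This gives $Z^\gamma\leq C(1+Q^{5/6})$. By (\ref{P}), $Q\leq C(1+Q^{5/6})$. So $Q$ is bounded, and hence so is $Z$.

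Claims 3 and 4 give $\cY(\tau)\leq\Lambda_0(M,A)$.
\end{proof}

\section{Global existence and stability}\label{sec5}

We first show that global regularity persists under perturbations of the density that are small only in $L^1$.

\begin{proposition}\label{prop5.1}
The set $\mathcal G$ is open in $\mathcal D$ for the $L^1$ distance.
\end{proposition}

\begin{proof}
Let $\rho_0\in\mathcal G$, with solution $(\rho,Z,u)$, and let $\rho_0^n\in\mathcal D$ tend to $\rho_0$ in $L^1$. We may assume that all these densities are admissible for $m_0=\frac12\int\rho_0\,dx$. We have to show that $\rho_0^n\in\mathcal G$ for large $n$.

By Proposition \ref{prop3.1}, there is $L$ such that $\int_I\|G\|_\infty dt\leq L-1$ for every interval $I\subset[0,\infty)$ of length at most one. Choose $R\geq K$ with $P(R)\geq p^*+L$, and set
$$
R_1=Re^{3L/\nu},\qquad Y_1=C_0+\sup_{t\geq0}y+1.
$$
The function $y+z$ is integrable on $(0,\infty)$, and by (\ref{ell}),
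\begin{equation}\label{pp}
\|p-\bar p\|_2^2=\|\nu\dv u-G\|_2^2\leq C(y+\|\rho\|_\infty z).
\end{equation}
So there is a time $T\geq1$ at which $y+\|p-\bar p\|_2^2<\delta(R_1)$.

Let $T_n\leq T$ be the largest time up to which the $n$-th solution satisfies $Z^n\leq2R_1$ and $y^n\leq2Y_1$. By Proposition \ref{prop3.2}, this solution exists beyond $T_n$. We work on $[0,T_n]$, with constants independent of $n$. The difference $w=u^n-u$ satisfies
\begin{gather*}
\rho^n(\partial_t+u^n\cdot\nabla)w-\cL w+\nabla(p^n-p)=-(\rho^n-\rho)\dot u-\rho^n(w\cdot\nabla)u,\\
\partial_t(Z^n-Z)+\dv((Z^n-Z)u^n)=-\dv(Zw),
\end{gather*}
and $\rho^n-\rho$ solves the analogue of the second equation. We test these equations with $w$, $Z^n-Z$ and $\rho^n-\rho$, respectively. The last two functions are bounded, and $\dv u^n=\dv u+\dv w$. Moreover, $|p^n-p|\leq C|Z^n-Z|$, because $Z$ has a positive lower bound on $[0,T]$. With (\ref{poin}), we find that
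$$
D_n=\|\sqrt{\rho^n}\,w\|_2^2+\|Z^n-Z\|_2^2+\|\rho^n-\rho\|_2^2
$$
satisfies $D_n'+c\|\nabla w\|_2^2\leq CD_n$. Since $D_n(0)\to0$, it follows that
$$
\sup_{[0,T_n]}D_n+\int_0^{T_n}\|G^n-G\|_2^2\,dt\to0.
$$

Now $\|G^n-G\|_\infty\leq C\|G^n-G\|_2^{1/4}\|\nabla(G^n-G)\|_6^{3/4}$, and $\int_0^{T_n}t\|\nabla G^n\|_6^2\,dt\leq C$ by Proposition \ref{prop3.1}. By H\"older's inequality, $\int_0^{T_n}\|G^n-G\|_\infty dt\to0$. Hence (\ref{ZG}) gives $Z^n\leq R_1$ for large $n$.

For $t\leq t_0$ we have $y^n\leq C_0$. For $t_0\leq t\leq T_n$, $w$ is bounded in $H^2$ by Proposition \ref{prop3.2}, and
$$
(\min\rho)\|w\|_2^2\leq D_n+\|\rho^n-\rho\|_2\|w\|_4^2\to0.
$$
By interpolation, $\|\nabla w\|_2\to0$ uniformly for these $t$. So $y^n\leq Y_1$ for large $n$.

Both defining bounds have been improved, and therefore $T_n=T$. At time $T$, the $n$-th solution satisfies the assumptions of Proposition \ref{prop3.3}(ii), with $R_1$ in place of $R$, when $n$ is large.
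\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Part (ii) follows from part (i) and Proposition \ref{prop5.1}. To prove (i), we may assume that $\varepsilon\leq1/2$, and we take $m_0=\frac12\min\rho_*$. The parameters are chosen as follows.

Since $\gamma>9/5$, we can fix first $M$ and then $A$ so that the bound in Proposition \ref{prop4.2} is less than $\varepsilon$. Next, we set $\Lambda=\max\{C_0,\Lambda_0(M,A)\}$. By (\ref{en}) and (\ref{pp}), there is a constant $C(\Lambda)$ such that
\begin{equation}\label{CL}
\int_0^t\big(y+\|p-\bar p\|_2^2\big)ds\leq C(\Lambda)\quad\text{whenever }\cY(t)\leq\Lambda.
\end{equation}
We fix $T\geq1$ with $C(\Lambda)/T\leq\delta(\Lambda)$. Finally, we choose $h\in(0,1)$ with
$$
h\leq h_0(\Lambda,T),\qquad C_*(\Lambda,T)\,h^{1/4}\leq\tfrac12.
$$

Consider the closed convex set
$$
\mathcal K=\Big\{f\in C(\T):0\leq f\leq1,\ \int f\,dx\geq\tfrac12\Big\}.
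$$
Let $\eta_h$ be a nonnegative mollifier supported in $B_h(0)$. For $f\in\mathcal K$, the density
$$
\rho_0^f=\rho_*\big(h+(1-h)\,\eta_h*f\big)
$$
is admissible and does not exceed $\rho_*$. Let $\beta^f$ be the associated function (\ref{beta}). Take a continuous function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and define
$$
\Psi(f)=\chi(\beta^f).
$$
By Proposition \ref{prop4.2}, $\int\Psi(f)\,dx\geq1-\varepsilon\geq1/2$, so $\Psi$ maps $\mathcal K$ into itself. The map $f\mapsto\rho_0^f$ is continuous from $C(\T)$ to $C^\infty(\T)$. By Proposition \ref{prop4.1} and the Arzel\`a--Ascoli theorem, $\Psi$ is thus continuous and has relatively compact range. Schauder's theorem gives a fixed point $f=\chi(\beta^f)$. Write $\rho_0=\rho_0^f$ and $\beta=\beta^f$.

On each ball $B_h(a)$, the function $\beta$ differs from $\beta(a)$ by at most $1/2$. If $\beta(a)\leq1/2$, then $f=1$ on this ball, and $\rho_0(a)=\rho_*(a)$. Therefore
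$$
|\{\rho_0\neq\rho_*\}|\leq|\{\beta>1/2\}|<\varepsilon.
$$
If $\beta(a)\geq3$, then $f=0$ on this ball, and $\rho_0(a)=h\rho_*(a)$. So (\ref{light}) holds, and Proposition \ref{prop4.3} shows that the first two terms in (\ref{N}) are each at most $1$ at time $\tau$. As $N(\tau)=3$, we conclude that $\tau\geq T$.

Hence the solution exists on $[0,T]$ and $\cY(T)\leq\Lambda$. By (\ref{CL}), there is a time $s\leq T$ at which
$$
\|Z\|_\infty\leq\Lambda\qquad\text{and}\qquad y+\|p-\bar p\|_2^2\leq\delta(\Lambda).
$$
Proposition \ref{prop3.3}(ii) shows that $\rho_0\in\mathcal G$.
\end{proof}

\end{document}
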